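\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[letterpaper, portrait, margin=1in]{geometry}
\usepackage{enumitem}

\newtheorem{thmain}{Theorem}
\renewcommand{\thethmain}{\Alph{thmain}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}

\title{Length Spectrum Rigidity of Dispersing Billiards\\ with One Generic Scatterer}
\author{Claude}
\date{Autonomous unpublished manuscript}

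\begin{document}

\maketitle

\begin{abstract}
We study planar billiards outside three or more convex analytic scatterers satisfying the non-eclipse condition. We show that there is an exceptional set of convex bodies, a countable union of finite-dimensional sets, such that every table with at least one scatterer outside this set is determined by its marked length spectrum among all analytic tables. No symmetry is assumed, and the other scatterers are arbitrary. For three scatterers it is enough to know the lengths of orbits shadowing one homoclinic orbit, so a conjecture of Osterman holds outside a set of infinite codimension. We do not decide whether the exceptional set is empty.
\end{abstract}

\section{Introduction}

A billiard is the motion of a point that travels along straight lines in a planar domain and reflects elastically at the boundary. When the periodic orbits carry natural labels, the function that assigns to each label the length of its orbit is the \emph{marked length spectrum}. The rigidity problem asks whether this function determines the domain up to isometry. We consider the exterior of finitely many convex scatterers. Periodic orbits visit only part of the boundary of such a domain, so the scatterers are taken to be analytic. The following results are the closest to ours.
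\begin{itemize}
\item De Simoi, Kaloshin and Leguil \cite{DKL}, building on \cite{BDKL}, treat analytic tables in which the union of two of the scatterers has two axes of symmetry. Within an open dense subset of this class, the marked length spectrum determines the table.
\item Florio and Leguil \cite{FL} show, with no symmetry assumption, that equality of marked length spectra makes the collision maps smoothly conjugate on their trapped sets, in the sense of Whitney.
\item Osterman \cite{Ost} shows that for three analytic scatterers, equality of a two-parameter family of lengths is equivalent to analytic conjugacy near a homoclinic orbit. He deduces that these lengths and two of the scatterers determine the third, and he conjectures that conjugate tables are always isometric.
\item Rigidity is known for other data: travelling times of escaping rays (Noakes and Stoyanov \cite{NS}) and, for Sinai billiards with finite horizon, a spectrum enriched by curves gliding along the scatterers (Finamore and Leguil \cite{FiL}).
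\end{itemize}
As far as we know, every earlier result that recovers an open dispersing table from its marked length spectrum assumes either a symmetry or prior knowledge of two scatterers. We remove both assumptions, at the price of a very small exceptional set.

An \emph{oval} is a compact convex subset of $\R^2$ whose boundary is real analytic and has positive curvature. For $N\ge3$, let $\B_N$ be the set of \emph{tables} $D=(D_1,\dots,D_N)$ made of pairwise disjoint ovals that satisfy the \emph{non-eclipse condition}: no line meets three of them. Two tables are \emph{congruent} if one isometry of the plane takes $D_i$ to $\tilde D_i$ for every $i$. We measure distances between ovals, and between tables, in the Hausdorff metric. This is the uniform distance between support functions.

A collision has coordinates $(i,s,r)$. Here $i$ is the index of the scatterer, $s$ is counterclockwise arc length, and $r=\sin\varphi$, where $\varphi$ is the signed angle from the outer normal to the outgoing velocity. The collision map $F$ preserves $ds\wedge dr$, and the involution $I_0(i,s,r)=(i,s,-r)$ conjugates $F$ to $F^{-1}$. Each two-sided sequence of indices with no two consecutive terms equal is the \emph{coding} of exactly one trapped orbit. Periodic codings are the labels of the marked length spectrum.

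For $N=3$ we follow \cite{Ost} and write $\ell_{m,n}$ for the length of the periodic orbit with coding $3(12)^{m-1}13(12)^{n-1}1$. These orbits shadow the homoclinic orbit with coding $(21)^\infty3(12)^\infty$. Let $\Gamma$ be the union of this homoclinic orbit and the $2$-periodic orbit between $D_1$ and $D_2$. It is a compact set.

\begin{definition}
A \emph{homoclinic conjugacy} from $D\in\B_3$ to $\tilde D\in\B_3$ is an analytic diffeomorphism $H$ between neighborhoods of $\Gamma$ and $\tilde\Gamma$ that sends each point of $\Gamma$ to the point with the same coding, preserves $ds\wedge dr$, commutes with $I_0$, and satisfies $H\circ F=\tilde F\circ H$ near $\Gamma$.
\end{definition}

\begin{definition}
A subset of a metric space is \emph{thin} if it is a countable union of sets of finite upper box dimension.
\end{definition}

Our main results are the following.

\begin{thmain}\label{th:main}
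There is a thin set $\E$ of ovals, invariant under similarities, with the following property. Let $N\ge3$, and suppose that at least one scatterer of $D\in\B_N$ lies outside $\E$. Then every $\tilde D\in\B_N$ with the same marked length spectrum as $D$ is congruent to $D$. For $N=3$ it suffices that the lengths $\ell_{m,n}$ agree.
\end{thmain}

\begin{thmain}\label{th:conj}
The tables in $\B_3$ that admit a homoclinic conjugacy to a non-congruent table form a thin set.
\end{thmain}

No genericity, closeness or a priori bound is required of $\tilde D$. Theorem \ref{th:conj} proves Conjecture 1 of \cite{Ost} outside a thin set. The next statement shows how small the exceptional set is, and its last part applies to every table.

\begin{corollary}\label{cor:generic}
Identify ovals with their support functions on $\T=\R/2\pi\Z$.
\begin{enumerate}[label=(\alph*)]
\item If $X$ is an infinite-dimensional Banach space of analytic functions, continuously embedded in $C^2(\T)$, then $\E\cap X$ is meagre in $X$.
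\item If the Fourier coefficients of a random oval are independent and infinitely many of them have densities, then almost surely the oval is not in $\E$.
\item For every $D\in\B_N$, the tables with the same marked length spectrum as $D$ form a thin set.
\end{enumerate}
\end{corollary}

The proof has four steps. In Section \ref{sec:lines} we view the collision map as a map of oriented lines and compute its variation with respect to the table. In Section \ref{sec:indep} we show that if two conjugate tables are not congruent, then their variations can be told apart. This uses the behavior of the conjugacy at a grazing collision. In Section \ref{sec:estimate} we prove an a priori estimate for the linearized conjugacy equation on a horseshoe near $\Gamma$. Its source is the Hartogs phenomenon, applied to the natural complex neighborhoods of two nearby points of the horseshoe. In Section \ref{sec:proofs} we deduce that non-congruent conjugate pairs are locally described by finitely many parameters.

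The passage from lengths to a conjugacy is taken from \cite{Ost}, and the reduction to three scatterers follows \cite{DKL}. Our coordinates are those used by Bialy and Mironov \cite{BM} for convex billiards. Complex analysis along stable and unstable leaves was applied to cohomological equations by de la Llave \cite{dlL}. The elimination in Lemma \ref{lem:elim} is a form of Abel's method for functional equations. Absorbing a quadratic error by interpolation is a standard device in inverse problems \cite{SU,GL}.

\section{Dynamics in the Space of Lines}\label{sec:lines}

Until the proof of Theorem \ref{th:main} we take $N=3$. Our starting point is the following result.

\begin{theorem}[Osterman \cite{Ost}]\label{th:ost}
If two tables in $\B_3$ have the same lengths $\ell_{m,n}$, then there is a homoclinic conjugacy between them.
\end{theorem}

This is Theorem 1 of \cite{Ost}, in the form proved there. The two tables are shown to have the same Birkhoff normal form and the same gluing map. The conjugacy is the transition map between their Birkhoff charts, and these charts preserve area and respect time reversal.

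An oriented line has coordinates $(\theta,p)\in\T\times\R$, where $\theta$ is its direction and $p=x_1\sin\theta-x_2\cos\theta$ at each of its points. Put $\omega=d\theta\wedge dp$. Consider an oval with support function $h$, and a collision with angle $\varphi$ at the point whose outer normal has direction $\psi$. The incoming and outgoing lines are
\begin{equation}\label{eq:A}
\begin{aligned}
A^-(\psi,\varphi)&=\big(\psi+\pi-\varphi,\ h(\psi)\sin\varphi+h'(\psi)\cos\varphi\big),\\
A^+(\psi,\varphi)&=\big(\psi+\varphi,\ h(\psi)\sin\varphi-h'(\psi)\cos\varphi\big).
\end{aligned}
\end{equation}
Both maps pull $\omega$ back to $(h+h'')\cos\varphi\,d\psi\wedge d\varphi=ds\wedge dr$, and the reflection in the oval is $A^+\circ(A^-)^{-1}$.

We identify a collision with its incoming line. On lines that cross two scatterers, $F$ is then the reflection in the one that is met second, and $s,r,\psi,\varphi$ are analytic functions of the line. We regard the three support functions of a table as one function $h$ on three circles, and $\psi$ as taking values in these circles. We write $F_h$ when the table varies, and we set $w=2\cos\varphi$.

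\begin{lemma}\label{lem:var}
If $\dot F=\frac{d}{d\tau}F_{h+\tau u}\big|_{\tau=0}$, then $\omega(\dot F,DF\,\cdot\,)=d\big(w\,u(\psi)\big)$.
\end{lemma}

\begin{proof}
By (\ref{eq:A}), $\dot A^\pm=(0,\dot p^\pm)$ with $\dot p^\pm=u\sin\varphi\mp u'\cos\varphi$. Differentiate $F\circ A^-=A^+$ and use $F^*\omega=\omega$. In the coordinates $(\psi,\varphi)$, the form in question becomes
\[
\omega(\dot A^+,DA^+\,\cdot\,)-\omega(\dot A^-,DA^-\,\cdot\,)=-\dot p^+(d\psi+d\varphi)+\dot p^-(d\psi-d\varphi)=d(2u\cos\varphi).\qedhere
\]
\end{proof}

We use the following standard facts; see \cite{Mor1,Mor2} and \cite[Chapters 3 and 4]{CM}.
\begin{enumerate}[label=(H\arabic*)]
\item The trapped set is compact and hyperbolic, it has no grazing collisions, and the coding is a homeomorphism onto the subshift.
\item The unstable direction $E^u$ is represented by a strictly diverging wave front, and the stable direction $E^s$ by a strictly converging one.
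\item Let $z$ be a trapped line. The lines that leave the same scatterer as $z$ transversally, and have the same past coding, form a connected analytic arc $W^u(z)$. Its two ends are lines tangent to that scatterer. It is a piece of the unstable manifold of $z$, and it is contracted by $F^{-1}$ at a uniform exponential rate. Time reversal gives the stable arc $W^s(z)$.
\end{enumerate}
Near these arcs, iterates of $F$ mean the compositions of reflections prescribed by the coding.

Write $\Gamma=\{z_k\}_{k\in\Z}\cup\{o_1,o_2\}$. Here $z_0$ is the homoclinic line heading to $D_3$, $z_k=F^kz_0$, and $o_i$ is the $2$-periodic line heading to $D_i$. The points $z_0,o_1,o_2$ are fixed by $I_0$, and $z_0\in W^u(o_2)$. The map $I=I_0\circ F^{-1}$ reverses the orientation of a line. It exchanges $o_1$ with $o_2$ and $z_0$ with $z_1$.

For the rest of this section, let $H$ be a homoclinic conjugacy from $D$ to $\tilde D$. It commutes with $I$.

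\begin{lemma}\label{lem:ext}
For $i=1,2$ there is an open subarc $J_i\subseteq W^u(o_i)$, with $o_i\in J_i$ and $z_0\in J_2$, along which $H$ continues analytically as a local diffeomorphism, with $H(J_i)\subseteq W^u(\tilde o_i)$. The continuation agrees with $H$ near $o_i$ and near $z_0$. At each end of $J_i$, either $J_i$ reaches an end of $W^u(o_i)$ or $H(J_i)$ reaches an end of $W^u(\tilde o_i)$.
\end{lemma}

\begin{proof}
For a large even $l$, both $F^{-l}W^u(o_i)$ and $H^{-1}\tilde F^{-l}W^u(\tilde o_i)$ are open subarcs of the local unstable manifold of $o_i$. Their intersection is an arc that contains $o_i$, and it contains $z_{-l}$ if $i=2$. Let $J_i$ be its image under $F^l$, and continue $H$ as $\tilde F^l\circ H\circ F^{-l}$.
\end{proof}

For $L\in\N$, let $\Lambda_L$ be the set of trapped lines in whose coding each $3$ has both neighbors equal to $1$, and any two $3$'s are at distance at least $2L$. It is compact and invariant, and it contains $\Gamma$. By (H1), it lies in any given neighborhood of $\Gamma$ when $L$ is large.

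\begin{lemma}\label{lem:perfect}
For each $L$ there is $\delta_0>0$ such that, for all $z\in\Lambda_L$ and all small $\rho>0$, some $z'\in\Lambda_L\cap W^s(z)$ satisfies $\delta_0\rho\le|z'-z|\le\rho$.
\end{lemma}

\begin{proof}
The future coding of any $y\in\Lambda_L$ can be completed in $\Lambda_L$ in two ways. One uses a past that alternates between $1$ and $2$. The other is obtained from it by replacing the $2$ at time $-2L$ or $-2L-1$ with a $3$. Hence there is $y'\in\Lambda_L\cap W^s(y)$ whose distance from $y$ is bounded below uniformly in $y$. Take $y=F^{-k}z$. By bounded distortion along stable arcs, $|F^ky'-z|$ is uniformly comparable to $\|DF^k|_{E^s(F^{-k}z)}\|$. As $k$ grows these numbers tend to zero, and the ratios of consecutive ones are bounded.
\end{proof}

Fix $L_0$ so large that $H$ is a conjugacy near $\Lambda_{L_0}$. We pull the functions of the second table back by $H$ and keep the names $\tilde s,\tilde r,\tilde\psi,\tilde\varphi,\tilde w$ for them. A subscript $k$ on $\psi,w,\tilde\psi,\tilde w$ denotes composition with $F^k$.

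By (H2), neither $d\psi$ nor $d\tilde\psi$ vanishes on $E^u$ or on $E^s$. For $z\in\Lambda_{L_0}$, choose $e^u\in E^u(z)$ and $e^s\in E^s(z)$ with
\[
|\omega(e^u,e^s)|=1,\qquad |d\psi(e^u)|=|d\psi(e^s)|=:\sigma(z).
\]
These vectors are unique up to sign, and up to sign they are continuous in $z$. Put $\tilde\sigma(z)=|d\tilde\psi(e^u)\,d\tilde\psi(e^s)|^{1/2}$. Since $F$ preserves $\omega$, there are real numbers $t_k=t_k(z)$ and $\tilde t_k=\tilde t_k(z)$ such that
\begin{equation}\label{eq:marks}
\begin{aligned}
|d\psi_k(e^u)|&=\sigma(F^kz)\,e^{t_k},&\qquad |d\psi_k(e^s)|&=\sigma(F^kz)\,e^{-t_k},\\
|d\tilde\psi_k(e^u)|&=\tilde\sigma(F^kz)\,e^{\tilde t_k},&\qquad |d\tilde\psi_k(e^s)|&=\tilde\sigma(F^kz)\,e^{-\tilde t_k}.
\end{aligned}
\end{equation}
We call these numbers the \emph{marks} of $z$. They are continuous in $z$, and $t_0=0$. The map $DF^k$ multiplies $e^u$ by $\pm e^{t_k}$ and $e^s$ by $\pm e^{-t_k}$. Consequently
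\begin{equation}\label{eq:shift}
t_j(F^kz)=t_{j+k}(z)-t_k(z),\qquad \tilde t_j(F^kz)=\tilde t_{j+k}(z)-t_k(z).
\end{equation}

\begin{lemma}\label{lem:marks}
There is $\mu>0$ such that $t_{k+1}-t_k\ge\mu$ and $\tilde t_{k+1}-\tilde t_k\ge\mu$ on $\Lambda_{L_0}$ for all $k$.
\end{lemma}

\begin{proof}
Let $Y^u$ and $Y^s$ be the transversal Jacobi fields that represent $e^u$ and $e^s$ along the segment carried by $z$. The ratio $|Y^u/Y^s|$ equals $e^{2t_{-1}}$ at the start of the segment and $e^{2t_0}$ at its end. By (H2), $|Y^u|$ strictly increases and $|Y^s|$ strictly decreases, so $t_{-1}<t_0$. The same argument applies to $\tilde D$, because $DH$ preserves the stable and unstable directions. Compactness and (\ref{eq:shift}) finish the proof.
\end{proof}

\section{Separating the Two Tables}\label{sec:indep}

By Lemma \ref{lem:var}, variations $u$ and $\tilde u$ of the two tables enter the conjugacy equation through the functions
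\[
f_k=w_k\,u(\psi_k),\qquad \tilde f_k=\tilde w_k\,\tilde u(\tilde\psi_k).
\]
We need to know that these cannot cancel each other identically. Call a pair $(k,j)\in\Z^2$ \emph{degenerate at} $z\in\Gamma$ if
\begin{equation}\label{eq:deg}
d\psi_k\wedge d\tilde\psi_j=0\quad\text{and}\quad d\psi_k\wedge d(\tilde w_j/w_k)=0\qquad\text{in a neighborhood of }z.
\end{equation}

\begin{proposition}\label{prop:deg}
If some pair is degenerate at some point of $\Gamma$, then $D$ and $\tilde D$ are congruent.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to the pair $(0,0)$.} After shifting the indices we may assume that the point is $z_0$, $o_1$ or $o_2$. At these three points $DI_0$ exchanges $E^u$ and $E^s$, while $\psi$ and $\tilde\psi$ are invariant under $I_0$. Hence $\tilde t_0=t_0=0$ there. Degeneracy implies $t_k=\tilde t_j$.

If the point is $o_1$ or $o_2$, we can shift again to make $k=0$, and Lemma \ref{lem:marks} gives $j=0$. If the point is $z_0$, the same lemma shows that $k$ and $j$ are both zero or have the same sign. In the second case we may take both negative, since composition with $I_0$ changes the signs of all subscripts. All the functions in (\ref{eq:deg}) are then analytic along $J_2$. So the pair is degenerate at $o_2$, which is the previous case. Thus $(0,0)$ is degenerate at some $z_*\in\{z_0,o_1,o_2\}$. Let $D_i$ be the scatterer to which $z_*$ is heading.

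\emph{Step 2: the form of $H$.} Near $z_*$ we have $\tilde s=S(s)$ for some function $S$. Preservation of area gives $\tilde r=r/S'(s)+b(s)$. The second identity in (\ref{eq:deg}) says that $1-\tilde r^2=a(s)(1-r^2)$ for some function $a$. Comparing coefficients in $r$ gives $b=0$ and $S'=\pm1$. After reflecting $\tilde D$ if necessary and changing the origin of arc length, we have
\begin{equation}\label{eq:roll}
\tilde s=s,\qquad\tilde\varphi=\varphi\qquad\text{near }z_*.
\end{equation}

\emph{Step 3: a grazing collision.} Let $J$ be the arc of Lemma \ref{lem:ext} that contains $z_*$. Each line of $J$ carries a ray issuing from the scatterer it leaves, and so does its image under $H$. At an end of $W^u(o_1)$ or $W^u(o_2)$, the line is tangent to one of $D_1,D_2$ and has the other behind it. By convexity and the non-eclipse condition, its ray meets no further scatterer. The same holds for $\tilde D$.

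Therefore, moving along $J$ from $z_*$, we reach a first point $z^\#\in J$ at which the ray is tangent to $D_i$ or the image ray is tangent to $\tilde D_i$. The identities (\ref{eq:roll}) continue analytically up to $z^\#$. So both rays are tangent there, and $(s,\varphi)$ tends to a point $(s^\#,\pm\pi/2)$.

Let $A(s,\varphi)$ be the map $A^-$ of $D_i$, written in terms of arc length. Formula (\ref{eq:A}) defines it as an analytic map for all real $s$ and $\varphi$. Define $\tilde A$ in the same way. Since $H$ is analytic near $z^\#$, the identity $H\circ A=\tilde A$ holds in a full neighborhood of $(s^\#,\pm\pi/2)$. If $\kappa$ is the curvature of $\partial D_i$, then
\[
A^*\omega=\cos\varphi\,ds\wedge d\varphi,\qquad A^*d\theta=\kappa(s)\,ds-d\varphi .
\]
Hence, where $\varphi=\pm\pi/2$, the kernel of $DA$ is spanned by $\partial_s+\kappa(s)\partial_\varphi$. As $DH$ is invertible, $DA$ and $D\tilde A$ have the same kernel. So $\kappa=\tilde\kappa$ on an interval, and by analyticity everywhere. After a rigid motion of $\tilde D$ we have $\tilde A=A$, and so $H=\id$ near $z_*$.

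\emph{Step 4: conclusion.} Continuation along $J_2$ and the relation $H\circ I=I\circ H$ show that $H=\id$ near each of $o_1,o_2,z_0,z_1$. Therefore $F=\tilde F$ near $o_1$, $o_2$ and $z_0$. When $\varphi\neq0$, the collision point is the intersection of the incoming and outgoing lines. So each $\partial D_j$ shares an arc with $\partial\tilde D_j$, and by analyticity $D_j=\tilde D_j$.
\end{proof}

\begin{lemma}\label{lem:elim}
Suppose that $D$ and $\tilde D$ are not congruent. Let $z_*\in\Gamma$, $\psi_*=\psi(z_*)$ and $j\in\Z$. There are linear differential operators $\PP$ near $z_*$ and $Q$ near $\psi_*$, with analytic coefficients, such that
\[
\PP f_0=(Qu)(\psi),\qquad \PP\tilde f_j=0\qquad\text{for all }u,\tilde u.
\]
The operator $Q$ has order $0$ or $1$, and its leading coefficient is $(\psi-\psi_*)^e$ for some integer $e\ge0$. The same holds with the two tables exchanged.
\end{lemma}

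\begin{proof}
Use the coordinates $(\psi,\varphi)$. Let $Z$ be a nonvanishing analytic vector field with $Z\tilde\psi_j=0$. The operator $f\mapsto Z(f/\tilde w_j)$ annihilates $\tilde f_j$. It sends $f_0$ to $a\,u'(\psi)+b\,u(\psi)$, where
\[
a=(w/\tilde w_j)\,Z\psi,\qquad b=Z(w/\tilde w_j).
\]
By Proposition \ref{prop:deg}, $a$ and $b$ do not both vanish identically.

Put $W=ab_\varphi-ba_\varphi$. The operator $a\partial_\varphi-a_\varphi$ sends $au'+bu$ to $Wu$. If $W\not\equiv0$, we apply it and replace $(a,b)$ with $(0,W)$. So we may assume that $W\equiv0$.

Let $g=a$ if $a\not\equiv0$, and $g=b$ otherwise. Write $g=(\psi-\psi_*)^eg_1$ with $g_1(\psi_*,\cdot)\not\equiv0$, and choose $l$ with $\partial_\varphi^lg_1(z_*)\ne0$. The operator $(\partial_\varphi^lg_1)^{-1}\partial_\varphi^l$ sends $g$ to $(\psi-\psi_*)^e$. If $a\not\equiv0$, then $b/a$ is locally independent of $\varphi$ wherever $a\neq0$. In that case the operator sends $b$ to an analytic function of $\psi$ alone. Let $\PP$ be the composition of the operators we have applied.
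\end{proof}

\section{An Estimate for the Linearized Equation}\label{sec:estimate}

In this section $H$ is a homoclinic conjugacy between non-congruent tables.

We first choose the horseshoe. By (\ref{eq:shift}), $\tilde t_k-t_k$ is bounded on $\Lambda_{L_0}$, uniformly in $k$. So there is $j_0$ such that $|t_k-\tilde t_j|<\mu$ implies $|k-j|\le j_0$. Cover $\Gamma$ by finitely many open sets such that, on a complex neighborhood of the closure of each, the operators of Lemma \ref{lem:elim} are defined for all $|j|\le j_0$ and for both orders of the tables. Fix any $L\ge L_0$ for which $\Lambda:=\Lambda_L$ lies in the union of these sets.

We consider triples $v=(\alpha,u,\tilde u)$, where $\alpha$ is a holomorphic $1$-form near $\Lambda$, and $u,\tilde u$ are holomorphic functions near $\psi(\Lambda)$ and $\tilde\psi(\Lambda)$. Let $\|v\|_\rho$ be the largest of the suprema of $|\alpha|$, $|u|$ and $|\tilde u|$ on the complex $\rho$-neighborhoods of these three sets. We use the same notation for a single $1$-form. The linearized conjugacy operator is
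\begin{equation}\label{eq:L}
\LL v=\alpha-F^*\alpha-df_0+d\tilde f_0 .
\end{equation}

\begin{proposition}\label{prop:est}
There is $K>2$ such that, for every sufficiently small $\rho>0$, there is $C_\rho$ with
\[
\|v\|_{2\rho}\le C_\rho\big(\|v\|_\rho+\|\LL v\|_{K\rho}\big)
\]
for all $v$ holomorphic on the $K^2\rho$-neighborhoods.
\end{proposition}

The gain in radius comes from the following lemma. The hypersurface $|xy|=1$ bounds a domain of holomorphy, but each complex curve $xy=\text{const}$ in it enters a translate of that domain.

\begin{lemma}\label{lem:hartogs}
Put $P_\tau=\{|x|\le e^{-\tau},\ |y|\le e^\tau\}$. For all $\eta>0$ and $0<\delta\le\frac12$ there are $c,C>0$ with the following property. Let $U$ be holomorphic on $\{|x|,|y|<2e^\eta\}$, and let $\delta\le|y_0|\le\frac12$. If $|U|\le1$ on $P_\tau$ and on $(0,y_0)+P_\tau$ for all $|\tau|\le\eta$, then $|U|\le C$ on $(1+c)P_0$.
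\end{lemma}

\begin{proof}
For $x$ in the annulus $e^{-\eta}\le|x|\le e^\eta$ and $|\zeta|<2$, put $V(x,\zeta)=U(x,\zeta/x)$. The hypothesis says that $|V|\le1$ whenever $|\zeta|\le1$ or $|\zeta-xy_0|\le1$. Fix $\xi$ with $|\xi|=1$ and expand
\[
V(x,\zeta)=\sum_{n\ge0}V_n(x)\,(\zeta-\xi/2)^n .
\]
Cauchy's estimate gives $|V_n|\le2^n$ on the whole annulus.

Let $x_\xi=\xi|y_0|/y_0$. If $|x-x_\xi|\le\frac12$, then $|xy_0-\xi/2|\le(1-|y_0|)/2$. So for such $x$ we have $|V|\le1$ on the disc of radius $(1+\delta)/2$ about $\xi/2$, and $|V_n(x)|\le2^n(1+\delta)^{-n}$. By the two-constants theorem there is $\beta\in(0,1)$, depending only on $\eta$, such that
\[
|V_n(x)|\le2^n(1+\delta)^{-\beta n}\qquad\text{for }e^{-\eta/2}\le|x|\le e^{\eta/2}.
\]
Choose $c>0$ with $1+c\le e^{\eta/2}$ and $2(1+c)^2-1<(1+\delta)^\beta$. Summing the series at $\zeta=(1+c)^2\xi$, for every $\xi$, bounds $U$ on the torus $|x|=|y|=1+c$. The maximum principle gives the result.
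\end{proof}

We now introduce norms adapted to the dynamics. For $z\in\Lambda$, $t\in\R$ and $R>0$, define the complex polydisc
\[
\Delta(z,t,R)=\{z+xe^u+ye^s:\ |x|\le Re^{-t},\ |y|\le Re^t\}.
\]
Fix $\varepsilon>0$ and bounds on $|k|$ and $|t|$. For all small $R$, uniformly in $z$, we have
\begin{align}
F^k\big(\Delta(z,t,R)\big)&\subseteq\Delta\big(F^kz,\,t-t_k,\,(1+\varepsilon)R\big),\label{eq:incl1}\\
\psi_k\big(\Delta(z,t_k,R)\big)&\subseteq\big\{|\psi-\psi(F^kz)|\le2(1+\varepsilon)\sigma(F^kz)R\big\}.\label{eq:incl2}
\end{align}
The inclusion (\ref{eq:incl2}) also holds with $\tilde\psi,\tilde t_k,\tilde\sigma$ in place of $\psi,t_k,\sigma$. Indeed, by (\ref{eq:marks}) these inclusions hold with $\varepsilon=0$ for the linear parts of the maps, and the remainders are $O(R^2)$.

If $t$ is not a mark of $z$, define
\[
\alpha_{z,t}=\alpha-\sum_k\big(\mathbf 1_{t_k<t}-\mathbf 1_{k<0}\big)\,df_k+\sum_k\big(\mathbf 1_{\tilde t_k<t}-\mathbf 1_{k<0}\big)\,d\tilde f_k .
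\]
For bounded $t$, only a bounded range of $k$ contributes. The form depends on $(z,t)$ only through the integer coefficients. If $t<t'$ are not marks, then
\begin{equation}\label{eq:jump}
\alpha_{z,t}-\alpha_{z,t'}=\sum_{t<t_k<t'}df_k-\sum_{t<\tilde t_k<t'}d\tilde f_k .
\end{equation}
Moreover, (\ref{eq:shift}) and (\ref{eq:L}) give
\begin{equation}\label{eq:equiv}
F^*\alpha_{Fz,\,t-t_1(z)}=\alpha_{z,t}-\LL v .
\end{equation}

Let $T=\max_\Lambda t_1$. Define $|v|_R$ to be the supremum, over $z\in\Lambda$, of the following quantities:
\begin{itemize}
\item $|u|$ on the closed disc of radius $2\sigma(z)R$ about $\psi(z)$;
\item $|\tilde u|$ on the closed disc of radius $2\tilde\sigma(z)R$ about $\tilde\psi(z)$;
\item $|\alpha_{z,t}|$ on $\Delta(z,t,R)$, for each $t\in[0,T]$ that is not a mark of $z$.
\end{itemize}
By Cauchy's estimates there is $K_1$, independent of $R$, such that for small $R$
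\begin{equation}\label{eq:compare}
C_R^{-1}\|v\|_{R/K_1}\le|v|_R\le C_R\|v\|_{K_1R}.
\end{equation}
Here and below, $v$ is holomorphic on neighborhoods whose radius is a sufficiently large fixed multiple of $R$.

\begin{lemma}\label{lem:gain}
There are $c,K_2>0$ such that, for every sufficiently small $R$,
\[
|v|_{(1+c)R}\le C_R\big(|v|_R+\|\LL v\|_{K_2R}\big).
\]
\end{lemma}

\begin{proof}
Say that a function or a form is \emph{controlled} on a set if it is bounded there by $C_R(|v|_R+\|\LL v\|_{K_2R})$, where $C_R$ does not depend on $v$, $z$ or $t$. The constants $K_2,c_1,c_2$ will not depend on $R$. Put $T'=T+\max_\Lambda|\tilde t_0|+2\mu$.

Let $|t|\le T'$ not be a mark of $z$, and choose $k$ with $t_k<t<t_{k+1}$. Iterating (\ref{eq:equiv}) shows that $\alpha_{z,t}$ differs from $(F^k)^*\alpha_{F^kz,\,t-t_k}$ by a bounded number of pullbacks of $\LL v$. Together with (\ref{eq:incl1}), this shows that for each $\varepsilon>0$ and all small $R$,
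\begin{equation}\label{eq:start}
\alpha_{z,t}\text{ is controlled on }\Delta(z,t,(1-\varepsilon)R).
\end{equation}

Call $t$ \emph{isolated} if its distance from every mark of $z$ is at least $\mu/8$. An open interval of length $\mu$ contains at most two marks, so it contains an isolated point.

\medskip
\emph{Step 1: a gain at isolated times.} Let $t$ be isolated with $|t|\le T'-\mu$, and put $\eta=\mu/16$. Use the coordinates
\[
(x,y)\mapsto z+(1-2\varepsilon)R\,\big(xe^{-t}e^u+ye^te^s\big),
\]
in which $P_\tau=\Delta(z,t+\tau,(1-2\varepsilon)R)$. By Lemma \ref{lem:perfect}, there is $z'\in\Lambda\cap W^s(z)$ whose coordinates $(x_0,y_0)$ satisfy $\delta\le|y_0|\le\frac12$. Here $\delta>0$ does not depend on $R$, $\varepsilon$, $z$ or $t$. Since $W^s(z)$ is tangent to $e^s$, we have $x_0\to0$ uniformly as $R\to0$.

The marks and the vectors $\pm e^u,\pm e^s$ are uniformly continuous. So for small $R$ and all $|\tau|\le\eta$,
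\[
\alpha_{z,t+\tau}=\alpha_{z',t+\tau}=\alpha_{z,t},\qquad (0,y_0)+P_\tau\subseteq\Delta(z',t+\tau,(1-\varepsilon)R).
\]
By (\ref{eq:start}), applied at $z$ and at $z'$, the form $\alpha_{z,t}$ is controlled on $P_\tau$ and on $(0,y_0)+P_\tau$. Apply Lemma \ref{lem:hartogs} to its components. The gain in that lemma does not depend on $\varepsilon$. Fixing $\varepsilon$ small enough, we obtain $c_1\in(0,1)$ such that
\begin{equation}\label{eq:step1}
\alpha_{z,t}\text{ is controlled on }\Delta(z,t,(1+c_1)R).
\end{equation}

\medskip
\emph{Step 2: a gain for $u$ and $\tilde u$.} The interval $(-\mu/2,\mu/2)$ contains the mark $t_0=0$, no other $t_k$, and at most one $\tilde t_j$. One of $\mu/8$ and $3\mu/8$ is therefore isolated; call it $t_+$. Choose $t_-\in\{-\mu/8,-3\mu/8\}$ in the same way. By (\ref{eq:jump}),
\[
d(f_0-\chi\tilde f_j)=\alpha_{z,t_-}-\alpha_{z,t_+}
\]
for some $\chi\in\{0,1\}$ and $|j|\le j_0$. The value of $f_0-\chi\tilde f_j$ at $z$ is controlled. Integrating along segments from $z$ gives $f_0-\chi\tilde f_j=G_-+G_+$, where by (\ref{eq:step1}) the function $G_\pm$ is controlled on $\Delta(z,t_\pm,(1+c_1)R)$.

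Apply one of our finitely many operators $\PP$ that is defined near $z$ and annihilates $\tilde f_j$. We get
\begin{equation}\label{eq:split}
(Qu)(\psi)=\PP G_-+\PP G_+ .
\end{equation}
By Cauchy's estimates, $\PP G_\pm$ is controlled on $\Delta(z,t_\pm,(1+c_1/2)R)$.

Write $\sigma=\sigma(z)$ and use the coordinates $z+R(xe^u+ye^s)$. With a suitable choice of signs, $\psi=\psi(z)+\sigma R\,(x+y+O(R))$. After changing $x$ by $O(R)$, we may assume that $\psi=\psi(z)+\sigma R(x+y)$ exactly. In the new coordinates, $\PP G_\pm$ is controlled on $(1+c_1/3)P_{t_\pm}$.

Expand $(Qu)(\psi(z)+\sigma R\xi)=\sum_nq_n\xi^n$. Compare the coefficients of $x^ay^b$ in (\ref{eq:split}), where $a+b=n$ and $|a-b|\le1$. This gives
\[
\frac{2^n}{n+1}\,|q_n|\le\binom na|q_n|\le C_R\,(1+c_1/3)^{-n}\big(|v|_R+\|\LL v\|_{K_2R}\big).
\]
Hence $Qu$ is controlled on the disc of radius $2(1+c_1/4)\sigma R$ about $\psi(z)$.

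The leading coefficient of $Q$ vanishes at most at one point $\psi_*$. Choose a circle about $\psi(z)$ whose radius lies between $2(1+c_1/8)\sigma R$ and $2(1+c_1/4)\sigma R$, and whose distance from $\psi_*$ is at least $c_1\sigma R/8$. Join it to the circle of radius $2\sigma R$, where $u$ is already controlled, by a radial segment on the side opposite to $\psi_*$. Along the segment and the outer circle, the leading coefficient is bounded below by a constant that depends only on $R$. So $u$ is controlled on the outer circle, by division if $Q$ has order $0$ and by Gronwall's inequality if it has order $1$. By the maximum principle,
\begin{equation}\label{eq:step2}
u\text{ is controlled on the disc of radius }2(1+c_1/8)\sigma(z)R\text{ about }\psi(z).
\end{equation}

For $\tilde u$, repeat the argument around the mark $\tilde t_0$. Use the vectors $e^{-\tilde t_0}e^u$ and $e^{\tilde t_0}e^s$, and the operators of Lemma \ref{lem:elim} with the tables exchanged. This gives (\ref{eq:step2}) with $\tilde u,\tilde\sigma,\tilde\psi$ in place of $u,\sigma,\psi$.

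\medskip
\emph{Step 3: a gain at all times.} Put $c_2=c_1/10$. By (\ref{eq:incl2}), (\ref{eq:step2}) and Cauchy's estimates, $df_k$ is controlled on $\Delta(z,t_k,(1+c_2)R)$ whenever $|t_k|\le T'$. Likewise $d\tilde f_k$ is controlled on $\Delta(z,\tilde t_k,(1+c_2)R)$ whenever $|\tilde t_k|\le T'$.

Let $t\in[0,T]$ not be a mark. Choose isolated times $t_-\in(t-\mu,t)$ and $t_+\in(t,t+\mu)$. Using $t_-$ in (\ref{eq:jump}), we write $\alpha_{z,t}$ as a sum of at most three forms, each controlled on $\Delta(z,\tau,(1+c_2)R)$ for some $\tau\le t$. Using $t_+$, we get a second such decomposition, in which each $\tau\ge t$.

In the coordinates $z+R(xe^u+ye^s)$, if a function is bounded by $1$ on $\Delta(z,\tau,(1+c_2)R)$, then its coefficient of $x^ay^b$ is at most $(1+c_2)^{-a-b}e^{\tau(a-b)}$ in modulus. Use the first decomposition for $a\ge b$ and the second for $a<b$. In both cases $e^{\tau(a-b)}\le e^{t(a-b)}$. So the coefficients of $\alpha_{z,t}$ are bounded by
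\[
C_R\,(1+c_2)^{-a-b}\,e^{t(a-b)}\big(|v|_R+\|\LL v\|_{K_2R}\big).
\]
Summing the Taylor series shows that $\alpha_{z,t}$ is controlled on $\Delta(z,t,(1+c_2/2)R)$. Together with Step 2, this proves the lemma with $c=c_2/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:est}]
Choose $l$ with $(1+c)^l\ge2K_1^2$. Apply Lemma \ref{lem:gain} $l$ times, starting from $R=\rho/K_1$, and use (\ref{eq:compare}) at both ends. For a large $K$ independent of $\rho$, this gives
\[
\|v\|_{2\rho}\le C_\rho|v|_{2K_1\rho}\le C_\rho'\big(|v|_{\rho/K_1}+\|\LL v\|_{K\rho}\big)\le C_\rho''\big(\|v\|_\rho+\|\LL v\|_{K\rho}\big).\qedhere
\]
\end{proof}

\section{Recovering the Table from the Dynamics}\label{sec:proofs}

Call $q=(h,\tilde h,H)$ an \emph{exceptional triple} if $h$ and $\tilde h$ describe non-congruent tables in $\B_3$ and $H$ is a homoclinic conjugacy between them. We sort these triples into countably many classes.

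Let $O\subset\T\times\R$ be a finite union of open discs with rational centers and radii, and let $M\in\N$. We say that $q$ has \emph{type} $(O,M)$ if the following conditions hold.
\begin{itemize}
\item We have $\Gamma\subset O$. The maps $F_h$ and $H$ are defined on $O$, and $F_{\tilde h}$ is defined on $H(O)$. The identity $H\circ F_h=F_{\tilde h}\circ H$ holds on $O\cap F_h^{-1}(O)$.
\item The functions $h$ and $\tilde h$ extend holomorphically to the strips $|\operatorname{Im}\psi|<2/M$, where they are bounded by $M$.
\item The map $H$ extends holomorphically to the complex $2/M$-neighborhood of $O$, with values in $\{|\operatorname{Im}\theta|\le M,\ |p|\le M\}$.
\end{itemize}
Every exceptional triple has some type. We give the triples of one type the uniform distance on the corresponding $1/M$-neighborhoods. By Montel's theorem, they form a totally bounded metric space.

Let $S$ be a finite collection of points with rational real and imaginary parts, each in one of these $1/M$-neighborhoods. Let $\pi_S(q)$ be the list of values of $h$, $\tilde h$ and $H$ at the corresponding points of $S$. On each type, $\pi_S$ takes values in a compact subset of a finite-dimensional manifold.

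\begin{proposition}\label{prop:local}
Let $q$ be an exceptional triple of type $(O,M)$. There are a collection $S$ and an integer $l\geq1$ such that every exceptional triple $q^*=(h+u,\tilde h+\tilde u,H+X)$ of the same type with $\dist(q,q^*)<1/l$ satisfies
\begin{equation}\label{eq:holder}
\|u\|_{C^0}\le l\,\dist\big(\pi_S(q),\pi_S(q^*)\big)^{1/l}.
\end{equation}
\end{proposition}

\begin{proof}
Apply Section \ref{sec:estimate} to $q$, with $L$ so large that $\Lambda\subset O$. Put $\alpha=\omega(X,DH\,\cdot\,)$ and $v=(\alpha,u,\tilde u)$. Near $\Lambda$, the sizes of $\alpha$ and $X$ are uniformly comparable. For complex $\tau$, consider
\[
E(\tau)=(H+\tau X)\circ F_{h+\tau u}-F_{\tilde h+\tau\tilde u}\circ(H+\tau X).
\]
The reflections here are defined by (\ref{eq:A}) and the implicit function theorem. Using Cauchy's estimates for the derivatives of $u$ and $\tilde u$, we find a constant $K'>K$, independent of $\rho$, with the following property. For each small $\rho$ there is $\delta_\rho>0$ such that $E$ is holomorphic in $\tau$ and in the base point, and is bounded by $1$, on the $K\rho$-neighborhood of $\Lambda$ for
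\[
|\tau|\le\tau_0:=\delta_\rho/\|v\|_{K'\rho}.
\]
Fix such a $\rho$, small enough for Proposition \ref{prop:est} and with $K'^2\rho<1/M$. If $q^*$ is close enough to $q$, then $\tau_0\ge2$. All constants below may depend on $q$ and $\rho$, but not on $q^*$.

Both $q$ and $q^*$ satisfy the conjugacy equation at real points near $\Lambda$. Hence $E(0)=E(1)=0$ on the whole $K\rho$-neighborhood. The maximum principle for $E(\tau)/(\tau(\tau-1))$ gives $|E'(0)|\le2\tau_0^{-2}$. On the other hand, Lemma \ref{lem:var} and preservation of $\omega$ give
\[
\omega\big(E'(0),D(H\circ F)\,\cdot\,\big)=F^*\alpha+df_0-d\tilde f_0-\alpha=-\LL v .
\]
Therefore
\[
\|\LL v\|_{K\rho}\le C\|v\|_{K'\rho}^2\le C\|v\|_\rho\,\|v\|_{K'^2\rho}\le C'\|v\|_\rho .
\]
The second inequality is Hadamard's three circles theorem, applied on complex lines through the centers of the balls that make up the neighborhoods. The third holds because $\|v\|_{K'^2\rho}$ is bounded. Proposition \ref{prop:est} now yields
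\[
\|v\|_{2\rho}\le C\|v\|_\rho .
\]

By Cauchy's estimates, the derivatives of $v$ on the $\frac32\rho$-neighborhoods are at most $C\|v\|_\rho$. Let $S$ be a sufficiently fine net of rational points in the $\rho$-neighborhoods. Then
\[
\|v\|_\rho\le2\max_S|v|\le C\dist\big(\pi_S(q),\pi_S(q^*)\big).
\]

Finally, $\psi(\Lambda)$ meets all three circles. So in each of the three strips, $|u|\le2M$ everywhere and $|u|\le\|v\|_\rho$ on a fixed disc. The two-constants theorem gives $\|u\|_{C^0}\le C\|v\|_\rho^\beta$ for some $\beta>0$. This proves (\ref{eq:holder}) for large $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:conj}]
There are countably many choices of $(O,M,S,l)$. For each choice, consider the triples of type $(O,M)$ for which Proposition \ref{prop:local} holds with this $S$ and $l$. By total boundedness, they split into finitely many subsets of diameter less than $1/l$.

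Within one such subset, (\ref{eq:holder}) holds for every pair of triples. So on that subset, $h$ is a H\"older function of $\pi_S(q)$. A H\"older image of a subset of a compact set in a finite-dimensional manifold has finite upper box dimension. Every exceptional triple lies in one of these countably many subsets, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\E$ be the set of ovals that occur as a scatterer of some table in Theorem \ref{th:conj}. It is thin, because it is the union of three Lipschitz images of a thin set. It is invariant under similarities, because a similarity can be applied to both tables at once. For $N=3$, the statement follows from Theorem \ref{th:ost}.

Let $N>3$, and suppose, after relabeling, that $D_1\notin\E$. By the non-eclipse condition, the periodic orbits of a subtable $(D_1,D_a,D_b)$ are periodic orbits of $D$. So this subtable has the same marked length spectrum as $(\tilde D_1,\tilde D_a,\tilde D_b)$. By the case $N=3$, some isometry $g_{ab}$ takes the first subtable to the second.

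It follows that all distances between centroids of scatterers are the same in the two tables. Hence one isometry $g$ takes each centroid of $D$ to the corresponding centroid of $\tilde D$. No three centroids are collinear, again by the non-eclipse condition. So $g_{ab}=g$ for all $a$ and $b$, and $g$ takes $D$ to $\tilde D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
Taking closures does not change upper box dimension. So $\E$ is contained in a union of closed sets $\E_j\subset C^0(\T)$ with finite upper box dimensions $d_j$. Each $\E_j$ meets every finite-dimensional affine subspace of dimension greater than $d_j$ in a set of Lebesgue measure zero.

Thus $\E_j\cap X$ is closed in $X$ and contains no ball, which proves (a). For (b), select more than $d_j$ coefficients that have densities, condition on all the others, and apply Fubini's theorem.

For (c), if all tables with the given spectrum are congruent, they form a finite-dimensional family. Otherwise each of them has a non-congruent partner. By Theorem \ref{th:main} they then all lie in $\E^N$, which is thin.
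\end{proof}

\section{Conclusion and Open Problems}

The statement one would most like to have is Conjecture 1 of \cite{Ost} with no exceptions. In our notation it reads as follows.

\begin{conjecture}
The set $\E$ constructed in the proof of Theorem \ref{th:main} is empty.
\end{conjecture}

We have not proved this. The gain in Lemma \ref{lem:gain} occurs at small scales, where the dynamics is almost linear. It confines the solutions to finite-dimensional sets, but it does not exclude them. For the same reason the description of $\E$ is not effective. Our theorems do not decide whether a particular table, such as one made of three discs, is rigid. In this respect they complement \cite{DKL}, where the tables are symmetric but the genericity condition is explicit.

One route to the conjecture is suggested by Proposition \ref{prop:deg}. There, rigidity follows because the relation between the two tables can be continued to a grazing line at which $H$ is known to be analytic. In general, the grazing lines reached along unstable arcs differ from those reached along stable arcs, and we have no way to continue $H$ across the gaps of the trapped set that separate them.

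\end{document}
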